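# The gonality of dynatomic curves and sharp uniform boundedness over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_1(n)$ be the curve of polynomials $z^d+c$ with a marked point of period $n$. The best known lower bound for its gonality was linear in $n$. We prove that the gonality is $(d-1)d^{n-2}+O(nd^{n/2})$. We also find the order of growth of the gonality for all preperiodic dynatomic curves and for the quotients $X_0(n)$. As a consequence, the largest number of preperiodic points of a non-isotrivial $z^d+c$ over a complex function field of gonality at most $\gamma$ is asymptotic to $d\log_d\gamma$.

## 1. Introduction

Fix $d\ge2$ and put $f(z)=z^d+c$. We work over $\mathbb C$, and implied constants depend only on $d$. The *gonality* of a curve, or of its function field, is the least degree of a nonconstant rational function on it.

Write $f^n(z)-z=\prod_{e\mid n}\Phi_e(z,c)$ and $\nu(n)=\deg_z\Phi_n$. From $\sum_{e\mid n}\nu(e)=d^n$ we get
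$$d^n-\nu(n)\le 2d^{n/2},\qquad d^n/2\le\nu(n)\le d^n. \tag{1}$$

The *dynatomic curves* are the irreducible components of the curves $f^k(z)=f^l(z)$, $k>l$. They are
$$Y_1(n):\ \Phi_n(z,c)=0,\qquad Y_1(m,n)^\zeta:\ \Phi_n(\zeta^{-1}f^{m-1}(z),c)=0,$$
where $m,n\ge1$ and $\zeta\ne1$ lies in the group $\mu_d$ of $d$-th roots of unity. Put $j=0$ and $\zeta=1$ in the first case, and $j=m-1$ in the second. We call $N=j+n$ the *length* of the curve. Its degree over the $c$-line is $d^j\nu(n)$.

Let $X_1(n)$ be the smooth projective model of $Y_1(n)$. Let $X_0(n)$ be its quotient by the automorphism $\sigma(z,c)=(f(z),c)$ of order $n$.

### Previous results

Doyle and Poonen [DP] proved that the gonalities of dynatomic curves tend to infinity, and deduced uniform boundedness of preperiodic points of $z^d+c$ over function fields. Their bounds in terms of the period are
$$\Big(\frac12-\frac1{2d}-o(1)\Big)n<\operatorname{gon}X_0(n)\le(1+o(1))\frac{d^n}{n},$$
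and the lower bound passes to $X_1(n)$. They point out the gap between the linear and the exponential bound; see also the survey [B+].

For fixed $n$, growth in $m$ can be obtained from the Castelnuovo–Severi inequality [DP], as it can for preimage curves [F+]. Ji and Xie [JX] recently proved that gonality tends to infinity for every non-isotrivial one-parameter family of rational maps, but their theorem gives no rate. For classical modular curves, Abramovich [A] proved that gonality is comparable to degree.

### New results

**Theorem 1.** Let $X$ be a dynatomic curve of eventual period $n$ and length $N$.

(a) If $n=5$ or $n\ge7$, then
$$(d-1)d^{N-2}-\tfrac12(n+d)\,d^{N-n/2}\ \le\ \operatorname{gon}X\ \le\ (d-1)d^{N-2}.$$
In particular, $\operatorname{gon}X_1(n)\sim(d-1)d^{n-2}$.

(b) For all dynatomic curves, $\operatorname{gon}X\asymp d^N$.

Part (b) is the dynamical analogue of Abramovich's theorem. The next result closes the Doyle–Poonen gap.

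**Theorem 2.** We have
$$\Big(1-\frac1d-o(1)\Big)\frac{d^{n-1}}n\le\operatorname{gon}X_0(n)\le\frac{d^{n-1}}n .$$
If $d\ge4$, then $\operatorname{gon}X_0(n)\sim d^{n-1}/n$.

If $d\ge5$ and $n$ is large, the trace $\tau=\sum_{i<n}f^i(z)$ is the unique function of least degree, up to Möbius transformations. In that case $\operatorname{gon}X_0(n)=w_n/(dn)$, where $w_n$ is the number of words in $\mu_d^n$ with exact cyclic period $n$ and nonzero sum.

Put $F=\mathbb C(c)$. A *portrait* is a nonempty finite set $G\subset\overline F$ with $f(G)\subset G$ and $\mu_dG=G$. Since $0$ is not preperiodic over $F$, the size of $G$ is a multiple of $d$.

**Theorem 3.** Every portrait $G$ of size $dN$ satisfies
$$N^{-7}\,[F(G):F]\ \ll\ \operatorname{gon}F(G)\ \le\ [F(G):F].$$

**Theorem 4.** Let $K$ range over the function fields of complex curves of gonality at most $\gamma$, and let $c$ range over $K\setminus\mathbb C$. As $\gamma\to\infty$:

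(a) The maximum number $B_d(\gamma)$ of preperiodic points of $z^d+c$ in $K$ satisfies
$$B_d(\gamma)-d\log_d\gamma\ \asymp\ \frac{\log\gamma}{\log\log\gamma}.$$

(b) The maximum period of a point of $K$ is $\log_d\gamma+O(1)$.

(c) The number of preperiodic $x\in\overline F$ with $\operatorname{gon}F(x)\le\gamma$ is $\asymp\gamma\log\gamma$.

Part (a) is the sharp form of the uniform boundedness theorem of [DP] over $\mathbb C$. Part (c) gives, for this family, the true order of the quantity bounded in [JX].

**Corollary 5.** The least $k$ for which $X_1(n)$ has infinitely many points of degree at most $k$ over $\mathbb Q$ lies between $(\frac12-o(1))(d-1)d^{n-2}$ and $(d-1)d^{n-2}$, for $n$ large.

### Method

In his proof of the structure theorem for the Mandelbrot set, Schleicher [S] replaces local analysis by symbolic dynamics and a global count. He counts parabolic parameters through the growth of the multiplier at $c=\infty$ [S, Lemma 2.3], and combines that count with the exclusion of wrong landing patterns.

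We use this count to exclude functions of small degree. Taking the points of an orbit as coordinates makes $X$ a component of a complete intersection, whose points at infinity are the symbolic itineraries. The other components meet $X$ at satellite parabolic points. Schleicher's argument counts these points exactly, and there are enough of them to force the other components to span a negative definite lattice on a generic surface.

This allows us to adapt the vector bundle method of Reider and Lazarsfeld [L], developed further in [HLU], from smooth complete intersections to this reducible one.

## 2. Results used

**(F1)** The curves $Y_1(n)$ are smooth and irreducible. This is due to Douady–Hubbard, Bousch, Lau–Schleicher and Morton; see [GO] for all $d$. The Galois group of $\Phi_n$ over $F$ consists of all permutations of the roots that commute with $f$ [Bo, LS, Mo].

**(F2)** The curves $Y_1(m,n)^\zeta$ are irreducible. For $j\ge1$ and $\zeta\in\mu_d\setminus\{1\}$, the polynomial $\Phi_n(\zeta^{-1}f^j(0),c)$ has $d^{j-1}\nu(n)$ roots, all simple. See [DP, §§2–3], which builds on work of Gao and of Hutz–Towsley.

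It follows by induction on $j$ that all affine dynatomic curves are smooth. Indeed, $(z,c)\mapsto(f(z),c)$ is étale for $z\ne0$, and on $z=0$ the $c$-derivative of the equation is nonzero by (F2).

**(F3)** For $c\in\mathbb C$, the map $f$ has at most one non-repelling cycle in $\mathbb C$, and none if $0$ is strictly preperiodic. Suppose $z_0$ has exact period $e$ and its multiplier is a primitive $q$-th root of unity, $q\ge1$. Then $z_0$ is a root of $f^{eq}(z)-z$ of multiplicity $q+1$. See [Mi], and the proof of [S, Lemma 5.2].

In this situation $eq$ is called the *ray period* of the parabolic parameter $c$. Möbius inversion gives
$$\operatorname{ord}_{z_0}\Phi_l(\cdot,c)=\mathbf 1_{l=e}+q\,\mathbf 1_{l=eq}. \tag{2}$$
If the multiplier is not a root of unity, the second term is absent.

**(F4)** On a smooth projective surface, the *positive cone* consists of the numerical classes with positive square and positive degree on ample divisors. By the Hodge index theorem, such a class has positive product with every nonzero class in the closure of the cone. That closure contains all nef classes.

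We use Bogomolov's theorem in the following form [L]. Let $V$ be a rank two bundle on a smooth projective surface over an algebraically closed field of characteristic zero, with $c_1(V)^2>4c_2(V)$. Then there is an exact sequence
$$0\to\mathcal O(A)\to V\to I_W(A')\to0$$
with $W$ finite and $A-A'$ in the positive cone.

**(F5)** For a finite extension $L'/L$ of function fields, $\operatorname{gon}L\le\operatorname{gon}L'\le[L':L]\operatorname{gon}L$.

If $g$ is an automorphism of a curve and $h\circ g\ne h$, then $g$ has at most $2\deg h$ fixed points. To see this, compose $h$ with a Möbius map to make it finite at the fixed points, and count the zeros of $h\circ g-h$.

## 3. Itineraries and parabolic points

Fix a dynatomic curve, with data $j,n,\zeta,N$. Give $\mathbb P^N$ coordinates $w,x_0,\dots,x_{N-1}$, and set $x_N=\zeta^{-1}x_j$. Let $Z$ be the subscheme defined by the $N-1$ forms
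$$A_i=(x_{i+1}w^{d-1}-x_i^d)-(x_1w^{d-1}-x_0^d),\qquad 1\le i\le N-1.$$

On $w=1$, put $z=x_0$ and $c=x_1-x_0^d$. The equations say that $x_i=f^i(z)$ for $i<N$, and that $f^n(y)=y$ for $y=\zeta^{-1}f^j(z)$. Thus the affine part of $Z$ is isomorphic to the reduced plane curve $\prod_{e\mid n}\Phi_e(y,c)=0$.

Let $Z_e$ be the closure of the component $\Phi_e(y,c)=0$, and put $X=Z_n$.

**Lemma 6.** The scheme $Z$ is a reduced complete intersection curve. Its points at infinity are the words $\omega\in\mu_d^N$ modulo scaling, and at these points $Z$ is smooth and transverse to $w=0$. Each $Z_e$ is smooth and irreducible, of degree $\delta_e=d^{j-1}\nu(e)$.

*Proof.* On $w=0$ the equations are $x_0^d=\dots=x_{N-1}^d$. They define $d^{N-1}$ reduced points, which gives the first two assertions. The affine part of $Z_e$ is smooth and irreducible by (F1) and (F2).

At each point at infinity, every affine coordinate $x_i$ has a simple pole, so $c$ has a pole of order $d$. Since $c$ has degree $d^j\nu(e)$ on $Z_e$, this component has $d^{j-1}\nu(e)$ points at infinity. ∎

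The next lemma is Schleicher's count. Here $\varphi$ is Euler's function.

**Lemma 7.** For a proper divisor $e$ of $n$, the scheme $X\cap Z_e$ has length $(d-1)\,e\,\varphi(n/e)\,\delta_e$.

*Proof.* The intersection is affine by Lemma 6. Since $\mathbb C[z,c]$ is free of rank $d^j$ over $\mathbb C[y,c]$, the length is $d^j$ times the number of zeros of $\Phi_n$ on $Y_1(e)$, counted with multiplicity.

Consider the multiplier $\lambda=(f^e)'(z)=d^e\prod_{i<e}f^i(z)^{d-1}$ on $Y_1(e)$. By Lemma 6 applied to $Y_1(e)$, it has a pole of order $e(d-1)$ at each of the $\nu(e)/d$ points at infinity. So it takes each finite value $e(d-1)\nu(e)/d$ times on $Y_1(e)$.

Put $q=n/e$ and write $f^n(z)-z=(f^e(z)-z)T$. Differentiating in $z$ gives $\lambda^q-1=(\lambda-1)T$ on $Y_1(e)$.

By (2), $\Phi_n$ vanishes at $p\in Y_1(e)$ exactly when $\lambda(p)$ is a primitive $q$-th root of unity. In that case no other factor $\Phi_l$ of $T$ vanishes at $p$, so $\operatorname{ord}_p\Phi_n=\operatorname{ord}_p(\lambda-\lambda(p))$. Summing over the $\varphi(q)$ primitive roots gives the result. ∎

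Assume now that $N\ge3$. Let $\Bbbk=\mathbb C(t_2,\dots,t_{N-1})$, with the $t_i$ independent variables. Define $S\subset\mathbb P^N_{\Bbbk}$ by
$$A_i=t_iA_1\qquad(2\le i\le N-1),$$
and let $H$ be its hyperplane class.

**Lemma 8.** The scheme $S$ is a smooth, geometrically connected complete intersection surface. We have $H^2=d^{N-2}$ and $\sum_{e\mid n}Z_e\sim dH$. The Picard group of $S$ over $\Bbbk$ is generated by $H$ and the $Z_e$ with $e<n$.

*Proof.* The equation $A_1=0$ cuts out $Z$ on $S$. Hence $S$ is a complete intersection surface, so it is geometrically connected, and the two formulas hold.

The ring of $S\setminus Z$ is a localization of the ring of $\mathbb P^N_{\mathbb C}\setminus\{A_1=0\}$: one inverts the nonzero polynomials in the $A_i/A_1$. Therefore $S\setminus Z$ is smooth and its class group is generated by $H$.

It remains to prove smoothness along $Z$. At a smooth point of $Z$ the differentials $dA_i$ are independent, and so are the $dA_i-t_i\,dA_1$.

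A singular point of $Z$ is a complex point of a plane curve, so its tangent space has dimension two. There the $dA_i$ satisfy exactly one relation $\sum b_i\,dA_i=0$ up to scale, with $b_i\in\mathbb C$. A relation among the $dA_i-t_i\,dA_1$ would force $b_1+\sum_{i\ge2}b_it_i=0$, which is impossible. So $S$ is smooth.

Thus $\operatorname{Pic}S$ is generated by $H$ and the components of $Z$. The relation $Z\sim dH$ eliminates $Z_n$. ∎

## 4. Extending functions to a surface

The following is the Reider–Lazarsfeld construction [L]. We include the proof because the field of definition matters.

**Lemma 9.** Let $S$ be a smooth projective geometrically connected surface over a field $\Bbbk$ of characteristic zero. Let $X\subset S$ be a smooth geometrically irreducible curve. Let $h\in\Bbbk(X)$ have degree $\gamma\ge1$, with $4\gamma<X^2$. Then there is a divisor $D$ defined over $\Bbbk$ such that:

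1. $h$ is the restriction of a ratio of two sections of $\mathcal O(D)$ with finitely many common zeros. In particular, $D$ is nef and $D\cdot X>0$.
2. $X-2D$ lies in the positive cone.
3. $4\gamma\ge X^2-(X-2D)^2$.

*Proof.* Write $h=u_0/u_1$, where $u_0,u_1$ generate $L=h^*\mathcal O(1)$. Let $V$ be the kernel of the surjection
$$\mathcal O_S^2\to L,\qquad(p_0,p_1)\mapsto p_0u_1-p_1u_0.$$
It is locally free of rank two, with $c_1=-X$ and $c_2=\gamma$. Over $\overline\Bbbk$, Bogomolov's theorem gives
$$0\to\mathcal O(-D)\to V\to I_W(D-X)\to0$$
with $X-2D$ in the positive cone. Computing $c_2$ gives $\gamma\ge D\cdot(X-D)$, which is assertion 3.

Measure degrees with an ample divisor defined over $\Bbbk$. Every Galois conjugate of the subsheaf $\mathcal O(-D)$ has larger degree than $I_W(D-X)$, so it maps to zero in that quotient. The subsheaf is therefore Galois invariant, and it descends to $\Bbbk$.

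The map $\mathcal O(-D)\to\mathcal O_S^2$ is a pair of sections $p_0,p_1$. Off $X$, their common zeros lie in $W$. If both vanished on $X$, then $2D-X$ would be linearly equivalent to an effective divisor, contrary to assertion 2. So they have finitely many common zeros, and $p_0u_1=p_1u_0$ gives $h=(p_0/p_1)|_X$. ∎

## 5. Proofs of Theorem 1(a), Theorem 2 and Corollary 5

Let $n=5$ or $n\ge7$, so that $\varphi(n)\ge4$. We work on the surface of Lemma 8. In this section, sums over $e$ run over the proper divisors of $n$. Put $\delta=\sum\delta_e$. By (1),
$$d\delta\le2d^{N-n/2}. \tag{3}$$

### The lattice of the other components

We have $\varphi(n)\le e\varphi(n/e)\le n-1$ and $4(d-1)\ge d+2$. Lemma 7 therefore gives
$$(d+2)\delta_e\le X\cdot Z_e\le(d-1)(n-1)\delta_e. \tag{4}$$

Let $E=\sum m_eZ_e$ with real coefficients. Using $Z_e\cdot Z=d\delta_e$ to eliminate $Z_e^2$, we find
$$-E^2=\sum m_e^2\,(X\cdot Z_e-d\delta_e)+\sum_{e<e'}(m_e-m_{e'})^2\,Z_e\cdot Z_{e'}\ \ge\ 2\sum m_e^2\delta_e. \tag{5}$$
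So the real span $U$ of these components is negative definite. By Cauchy–Schwarz and (5),
$$(H\cdot E)^2\le\tfrac\delta2\,(-E^2)\qquad(E\in U).$$

Write $H=H'+H_U$ with $H_U\in U$ and $H'\perp U$. Taking $E=H_U$ gives $-H_U^2\le\delta/2$. Hence
$$0<H'\cdot H=H'^2\le d^{N-2}+\delta/2, \tag{6}$$
and $H'$ lies in the positive cone. Finally, (4) gives
$$X^2=d(d^{N-1}-\delta)-\sum X\cdot Z_e\ \ge\ d^N-nd\delta. \tag{7}$$

### Proof of Theorem 1(a)

Let $h\in\mathbb C(X)$ have degree $\gamma\ge1$, and suppose first that $4\gamma<X^2$. Lemmas 8 and 9 give a divisor
$$D\sim kH+\sum m_eZ_e,\qquad k,m_e\in\mathbb Z .$$
By (F4), both $D\cdot H'=kH'^2$ and $(X-2D)\cdot H'=(d-2k)H'^2$ are positive. Thus $1\le k<d/2$.

The class $X-2D$ lies in $(d-2k)H'+U$, so its square is at most $(d-2k)^2H'^2$. Therefore
$$4\gamma\ge X^2-(d-2k)^2H'^2.$$

Now let $b$ be an integer with $1\le b\le d/2$. If $4\gamma\ge X^2$, or if $4\gamma<X^2$ and $k\ge b$, then $4\gamma\ge X^2-(d-2b)^2H'^2$. By (3), (6) and (7), this implies
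$$\gamma\ \ge\ b(d-b)d^{N-2}-\tfrac12(n+d)d^{N-n/2}. \tag{8}$$
The choice $b=1$ is always allowed, and it gives the lower bound.

For the upper bound, take $x_0-x_1=z-z^d-c$. It is nonconstant on $X$, since $z$ has degree greater than $d$ over $F$. Its poles are simple and lie at words with $\omega_0\ne\omega_1$. Modulo scaling there are $(d-1)d^{N-2}$ such words. ∎

**Example.** For $d=2$ no integer satisfies $1\le k<d/2$, so $\operatorname{gon}X\ge X^2/4$. For prime $n\ge5$ this says $\operatorname{gon}X_1(n)\ge2^{n-2}-(n+1)/4$. The function $x_0+x_1$ has degree $2^{n-2}-1$. In particular, $\operatorname{gon}X_1(5)=7$.

### Proof of Theorem 2

Take $X=X_1(n)$, so that $N=n$ and $\sigma$ shifts the coordinates $x_i$ cyclically. On $Z_e$ we have $x_{i+e}=x_i$. Hence all $\nu(n)$ words of exact period $n$ lie on $X$. By Lemma 6 they account for all its points at infinity.

It follows that $\tau=\sum x_i$ has degree $w_n/d$ on $X$, and degree $w_n/(dn)$ on $X_0(n)$. By the central limit theorem, the proportion of words with zero sum tends to zero, so $w_n\sim d^n$. This gives the upper bound. The lower bound follows from $\operatorname{gon}X_1(n)\le n\operatorname{gon}X_0(n)$.

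Now let $d\ge4$. Let $h$ be a nonconstant $\sigma$-invariant function on $X$ whose degree violates (8) for $b=2$. We show that $h$ is a Möbius function of $\tau$. The remaining assertions then follow, since $2(d-2)\ge d$, with strict inequality for $d\ge5$.

By the proof above, $4\deg h<X^2$ and $k=1$. Write $D\sim H+E^+-E^-$, where $E^\pm$ are effective integral combinations of the $Z_e$ with no common component. If $E^+\ne0$, then (5) gives
$$D\cdot E^+\le H\cdot E^++(E^+)^2\le\sum_{m_e>0}(m_e-2m_e^2)\delta_e<0 .$$
This is impossible because $D$ is nef. So $E^+=0$, and $h$ is a ratio of two sections of $\mathcal O_S(1)$.

Complete intersections are projectively normal, so $h=P/Q$ for linear forms $P,Q$ over $\Bbbk$. Expanding the relation $P=hQ$ in a $\mathbb C$-basis of $\Bbbk$, we may take $P$ and $Q$ to have complex coefficients.

Set $w=1$. The polynomial $P\cdot(Q\circ\sigma)-Q\cdot(P\circ\sigma)$ has degree at most two and vanishes on $X$. If it were nonzero, its top homogeneous part would vanish at $\nu(n)>d^n/2$ points of $\mu_d^n$. The Schwartz–Zippel bound allows at most $2d^{n-1}\le d^n/2$ such zeros. So the polynomial is zero.

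The forms $P,Q$ are not proportional. By unique factorization, they are eigenvectors of $\sigma$ with the same eigenvalue. The only eigenspace of linear forms with dimension greater than one is spanned by $w$ and $\sum x_i$. Hence $h$ is a Möbius function of $\tau$. ∎

### Proof of Corollary 5

By Frey's theorem [Fr, Proposition 2], a curve with infinitely many points of degree at most $k$ has gonality at most $2k$. This gives the lower bound. The fibres of $x_0-x_1$ over $\mathbb Q$ give the upper bound. ∎

## 6. Adding preimages

For a finite extension $L/F$, put $\rho(L)=\operatorname{gon}L/[L:F]$. By (F5), $\rho$ does not increase under field extension. By Theorem 1(a), we may fix $\kappa\in(0,1/4]$ such that
$$\operatorname{gon}X_1(n)\ge\kappa\,\nu(n)\quad\text{for all }n\ge1. \tag{9}$$

The next lemma adapts the tower arguments of [F+] and [DP] to portraits.

**Lemma 10.** Let $G$ be a portrait, let $y\in G\setminus f(G)$, and put $G'=G\cup f^{-1}(y)$. Then $[F(G'):F(G)]=d$, and
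$$\rho(F(G'))\ge\min\Big\{\rho(F(G)),\ \frac{d-1}{2d^2}\Big\}.$$

*Proof.* Put $\Delta=[F(G):F]$. We first show that $y-c$ has at least $(1-1/d)\Delta$ simple zeros on the curve of $F(G)$.

The point $y$ is not periodic, so $F(y)$ is the function field of some $Y_1(m,n)^\zeta$. By (F2) with $j=m$, the function $y-c$ has $d^{m-1}\nu(n)=[F(y):F]$ simple zeros on this curve, at distinct parameters $c_0$.

If $0$ is periodic at such a parameter, then its period is $n$ by (2). So $c_0$ is a root of $\Phi_n(0,c)$, which has degree $\nu(n)/d$. Thus $0$ is strictly preperiodic for at least $(1-1/d)[F(y):F]$ of these zeros.

Let $p$ be a place of $F(G)$ above one of the latter zeros. Choose $T=f^{k+l}(z)-f^k(z)$, with $l\ge1$, vanishing on $G$. All cycles at $c_0$ are repelling. By the chain rule, any root of $T(\cdot,c_0)$ whose forward orbit avoids $0$ is simple. In particular, $y(p)=c_0$ is a simple root.

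If some $x\in G$ had $x(p)=0$, then $f(x)$ and $y$ would specialize to this same simple root. They would then be equal, contrary to $y\notin f(G)$. As $G$ is forward invariant, every element of $G$ therefore specializes to a simple root. By Hensel's lemma, $F(G)/F$ is unramified at $p$. This proves the count.

The extension $F(G')=F(G)\big((y-c)^{1/d}\big)$ is thus cyclic of degree $d$, and a generator of its Galois group has at least $(1-1/d)\Delta$ fixed points. A nonconstant invariant function has degree at least $d\operatorname{gon}F(G)$. By (F5), a non-invariant function has degree at least $(1-1/d)\Delta/2$. Dividing by $d\Delta$ gives the result. ∎

Let $G$ be a portrait of size $dN$, and let $\Pi$ be its set of periodic points. Since $f$ is injective on $\Pi$, the portrait $\mu_d\Pi$ has size $d|\Pi|$. We obtain $G$ from it by $N-|\Pi|$ steps as in Lemma 10. Hence
$$[F(G):F(\Pi)]=d^{N-|\Pi|},\qquad \rho(F(G))\ge\min\Big\{\rho(F(\Pi)),\frac{d-1}{2d^2}\Big\}. \tag{10}$$

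**Proof of Theorem 1(b).** Apply (10) to the smallest portrait containing a given preperiodic point $x$. Then $F(G)=F(x)$ and $\Pi$ is a single cycle. The result follows from (9) and (1). ∎

## 7. Several cycles: proof of Theorem 3

### Curves in a product

Let $B,Y$ be smooth projective curves. For a divisor $E$ on $B\times Y$, put
$$\varepsilon(E)=2\,\big(E\cdot(B\times\mathrm{pt})\big)\big(E\cdot(\mathrm{pt}\times Y)\big)-E^2.$$
By the Hodge index theorem, this quadratic form is positive semidefinite, and the fibres lie in its kernel. The graph of a map $B\to Y$ of degree $k$ has self-intersection $k(2-2g_Y)$, where $g_Y$ is the genus of $Y$. So $\varepsilon=2kg_Y$ for such a graph.

**Lemma 11.** Let $X\subset B\times Y$ be a smooth irreducible curve, of degree $u>0$ over $Y$ and degree $v>0$ over $B$. Then
$$\operatorname{gon}X\ge\min\{uv/2,\ v\operatorname{gon}B,\ u\operatorname{gon}Y\}-\varepsilon(X)/4 .$$

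*Proof.* Let $\gamma=\operatorname{gon}X$. If $4\gamma\ge X^2=2uv-\varepsilon(X)$, we are done.

Otherwise take $D$ from Lemma 9, and put $\alpha=D\cdot(B\times\mathrm{pt})$ and $\beta=D\cdot(\mathrm{pt}\times Y)$. By (F4), these numbers are nonnegative and not both zero, and $2\alpha<u$. Since $(X-2D)^2\le2(u-2\alpha)(v-2\beta)$, Lemma 9 gives
$$\gamma+\varepsilon(X)/4\ \ge\ \alpha v+\beta(u-2\alpha).$$

If $\alpha>0$, the two sections of $\mathcal O(D)$ define a map of degree $\alpha$ on a general fibre $B\times\mathrm{pt}$. So $\alpha\ge\operatorname{gon}B$. If $\alpha=0$, then in the same way $\beta\ge\operatorname{gon}Y$. ∎

### Ramification

Put $F'=\mathbb C(s)$, where $c=-s^d$. For $L\supset F'$, put $\rho'(L)=\operatorname{gon}L/[L:F']=d\rho(L)$.

Fields generated over $F$ by periodic points are unramified at $c=0$, whereas $F'/F$ is totally ramified there. So passing to $F'$ does not change their degrees or Galois groups.

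Let $W_n$ be the splitting field of $\Phi_n$ over $F'$. It is unramified at $s=\infty$, since all poles of $c$ on $X_1(n)$ have order $d$. By (2), it ramifies only over parabolic parameters of ray period $n$. By (F3), the branch sets for different $n$ are disjoint.

Since $Y_1(n)$ is smooth, a root of multiplicity $k$ contributes a $k$-cycle to the local monodromy. The monodromy also commutes with $f$. By (2), it is therefore of one of two types:

- If $q=1$, it is an involution that exchanges two $f$-cycles and fixes all other roots.
- If $q>1$, it rotates one $f$-cycle and fixes all other roots.

Write $\nu=\nu(n)$ in the next two lemmas.

**Lemma 12.** We have $\rho'(W_n)\ge1/(4n\nu^2)$.

*Proof.* The group $\Gamma=\operatorname{Gal}(W_n/F')$ is generated by its inertia groups, because $\mathbb P^1$ is simply connected. A nonconstant function fixed by all of them lies in $F'$, so it has degree at least $|\Gamma|$.

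Any other nonconstant function is moved by some inertia generator $g$. Each conjugate of $g$ is determined by one moved root and its image. So the centralizer of $g$ has order at least $|\Gamma|/\nu^2$.

Take a point with stabilizer $\langle g\rangle$, a group of order at most $2n$. Its orbit under the centralizer consists of at least $|\Gamma|/(2n\nu^2)$ fixed points of $g$. Now apply (F5). ∎

**Lemma 13.** Let $L$ be generated over $F'$ by $a\ge1$ distinct cycles of period $n$. Then $\rho'(L)\ge\kappa^2/\big(4d^2(na)^7\big)$.

*Proof.* If $\kappa\nu<d(na)^3$, this follows from $L\subset W_n$ and Lemma 12. So assume $d(na)^3\le\kappa\nu$. In particular, $na\le\nu/2$.

Let $B_i$ be the curve of the field generated over $F'$ by the first $i$ cycles, and put $Y=B_1$. By (F1), its degree over the $s$-line is $\Delta_i=\prod_{l=0}^{i-1}(\nu-ln)$. By (9) and (F5), $\rho'(Y)\ge\kappa$.

The affine part of $Y$ is the smooth plane curve $\Phi_n(z,-s^d)=0$. The ramification divisor of $s$ is the zero divisor of $\partial_z\Phi_n$ on this curve. There $\partial_z\Phi_n$ divides $(f^n)'(z)-1$, which has degree $n(d-1)\nu$ by the multiplier count. Riemann–Hurwitz gives $2g_Y\le nd\nu$.

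Let $1\le i<a$. The fibre product $B_i\times_{\mathbb P^1}Y\subset B_i\times Y$ contains the $ni$ graphs given by the points of the marked cycles. By (F1), it has exactly one further component $X$, whose normalization is $B_{i+1}$.

We claim that $X$ is smooth. The fibre product is smooth unless both factors ramify. Suppose both ramify at a point of $X$. Then the new cycle and one of the marked cycles are both moved by the local monodromy, so $q=1$ and both ramification indices equal two. The fibre product locally has equation $\xi^2=\eta^2$, with two smooth branches. Both cycles specialize to the unique parabolic cycle, so one of the graphs passes through the point. That graph is one branch, and $X$ is the other. This proves the claim.

The fibre product is numerically a sum of fibres. Each graph comes from a map of degree $\Delta_i/\nu$. The triangle inequality for $\sqrt\varepsilon$ therefore gives
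$$\varepsilon(X)\le(ni)^2\cdot 2g_Y\Delta_i/\nu\le dn^3i^2\Delta_i .$$

Apply Lemma 11 with $v=\nu-ni\ge\nu/2$ and $u=\Delta_{i+1}/\nu$. Dividing by $\Delta_{i+1}=v\Delta_i$, we get
$$\rho'(B_{i+1})\ge\min\{1/4,\ \rho'(B_i),\ \rho'(Y)\}-\frac{dn^3i^2}{2\nu}.$$
By induction, $\rho'(B_a)\ge\kappa-d(na)^3/(6\nu)\ge\kappa/2$, which is more than required. ∎

### Proof of Theorem 3

Consider two covers $B,Y$ of the $s$-line with disjoint branch sets. Their fibre product $X$ is smooth. It is an ample divisor in $B\times Y$, so it is connected and hence irreducible. Also $\varepsilon(X)=0$. Thus degrees multiply, and Lemma 11 gives
$$\rho'(X)\ge\min\{1/2,\rho'(B),\rho'(Y)\}.$$

Let $\Pi$ be the periodic part of $G$, with $a_n$ cycles of period $n$. Then $\sum na_n=|\Pi|\le N$. Combining the periods one at a time and using Lemma 13, we obtain
$$\rho(F(\Pi))\ge\rho(F'(\Pi))\ge\frac{\kappa^2}{4d^3N^7}.$$
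By (10), the same bound holds for $\rho(F(G))$. The upper bound in the theorem is given by the function $c$. ∎

The proof also gives the degree formula
$$[F(G):F]=d^N\prod_n\prod_{i=0}^{a_n-1}\frac{\nu(n)}{d^n}\Big(1-\frac{i}{r_n}\Big),\qquad r_n=\frac{\nu(n)}n. \tag{11}$$

## 8. Proof of Theorem 4

**(a), upper bound.** Every finite set of preperiodic points in $K$ lies in a portrait $G\subset K$. Let $G$ have size $dN$, with $N\ge2$, and let it contain $r$ cycles.

At most $2\sqrt N$ cycles have period at most $\frac12\log_dN$. At most $2N/\log_dN$ cycles of $G$ have larger period. So $r=O(N/\log N)$.

The factors $1-i/r_n$ decrease with $i$. The geometric mean of any initial segment of them is therefore at least $(r_n!/r_n^{r_n})^{1/r_n}\ge1/3$. By (1) and (11), $[F(G):F]\ge6^{-r}d^N$. Theorem 3 and (F5) now give
$$\log_d\gamma\ge N-O(N/\log N).$$
Hence $N\le\log_d\gamma+O(\log\gamma/\log\log\gamma)$.

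**(a), lower bound.** Put $M=\lfloor\log_d\gamma\rfloor$, and let $n$ be the largest integer with $d^n\le M$. Let $\Pi$ consist of all points of period $n$. Then $|\Pi|\le M$, and $\Pi$ has $r=\nu(n)/n\gg M/\log M$ cycles.

Every portrait satisfies $|f(G)|=|G|/d$, so the step in Lemma 10 can always be applied. Enlarge $\mu_d\Pi$ in this way to a portrait $G$ of size $dN$, where
$$N=M+\big\lfloor\lfloor r/2\rfloor\log_d2\big\rfloor .$$
By (11),
$$\operatorname{gon}F(G)\le[F(G):F]\le d^N\,r!/r^r\le d^N2^{-\lfloor r/2\rfloor}\le\gamma .$$
So $B_d(\gamma)\ge dN$, which gives the lower bound.

**(b)** A point of period $n$ in $K$ gives an embedding $\mathbb C(X_1(n))\subset K$. By (F5), period $n$ occurs exactly when $\operatorname{gon}X_1(n)\le\gamma$. Apply Theorem 1(b).

**(c)** There are $1+(d-1)N$ dynatomic curves of length $N$. Each accounts for between $d^N/2$ and $d^N$ points of $\overline F$. By Theorem 1(b), all of them have gonality at most $\gamma$ when $d^N\le\gamma$, and none does when $d^N>C\gamma$, for a constant $C=C(d)$. Summing $Nd^N$ over these ranges gives the order $\gamma\log\gamma$. ∎

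Two refinements are not settled here: the leading constant for $\operatorname{gon}X_0(n)$ when $d=2,3$, and whether the factor $N^{-7}$ in Theorem 3 can be removed.
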